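\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\re}{re}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\St{{\rm St}}
\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fj{{\mathfrak j}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\ft{{\mathfrak t}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\bQ{{\mathbf Q}}

\begin{document}

\title[Plancherel measure for reductive $p$-adic groups]
{Plancherel measure for reductive $p$-adic groups: explicit formulas and
transfer-of-measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

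\begin{abstract}
Let $F$ be a nonarchimedean local field of any characteristic, let $G$ be a
connected reductive group over $F$, and let $\pi$ be a discrete series
representation of $G$ with cuspidal support $(M,\sigma)$. We prove a closed
formula for the formal degree of $\pi$. Its ingredients are the formal degree
of $\sigma$, the multiplicities of $\sigma$ in the Jacquet modules of $\pi$,
and one-variable residues of the $\mu$-function. This makes each Bernstein
component of Plancherel measure explicit in terms of supercuspidal data. We
deduce a transfer-of-measure theorem which needs no types. For quasi-split $G$
we show that, granted three expected properties of the local Langlands
correspondence, the formal degree conjecture reduces to generic supercuspidal
representations.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this article is to write down the Plancherel measure of an
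arbitrary reductive $p$-adic group in terms of supercuspidal data, with every
constant determined.

Aubert and Plymen \cite{AP} did this for $\GL(n,F)$ and $\GL(m,D)$. They
expressed each Bernstein component of Plancherel measure through a short list
of invariants of the cuspidal support, and they showed that it is proportional
to a component for another group. Their proofs rest on the Zelevinsky
classification, on Bushnell--Kutzko types and on the Jacquet--Langlands
correspondence. We use none of these, and we impose no condition on the group,
the field or the representation.

Let $G$ be the group of $F$-points of a connected reductive group over a
nonarchimedean local field $F$, with residue field of cardinality $q$.
According to Harish-Chandra, Plancherel measure has the form
\[
d\nu(\delta)=\mu^G_L(\delta)\,d(\delta)\,d\delta ,
\]
where $\delta$ runs through the discrete series of the Levi subgroups $L$ of
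$G$. The function $\mu^G_L$ is a product of rank one factors which depend only
on the cuspidal support of $\delta$. The problem is to find the formal degree
$d(\delta)$.

Let $\sigma$ be an irreducible supercuspidal representation of a Levi subgroup
$M$. Let $A_M$ be the split centre of $M$, let $\ell=\dim A_M/A_G$, and let
$W_\sigma$ be the stabilizer of $\sigma$ in $N_G(M)/M$. A \emph{flag} is a
strictly increasing chain of parabolic subgroups
\[
\bQ=(Q_0\subset Q_1\subset\cdots\subset Q_\ell=G)
\]
in which $Q_0$ has Levi factor $M$. Let $L_i\supset M$ be the Levi factor of
$Q_i$. Let $\varpi_i$ be the generator of $X^*(A_{L_{i-1}}/A_{L_i})\cong\ZZ$
which is positive for $Q_{i-1}\cap L_i$, and let $\chi_{u\varpi_i}$ be the
unramified character $|\varpi_i|^u$ of $L_{i-1}$. We attach to $\bQ$ the number
\begin{equation}\label{defR}
R(\bQ,\sigma)=\prod_{i=1}^{\ell}\Big(\log q\cdot\Res_{u=0}\,
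\mu^{L_i}_{L_{i-1}}(\sigma\otimes\chi_{u\varpi_i})\Big).
\end{equation}
Our main result, Theorem \ref{main}, says that every discrete series
representation $\pi$ of $G$ with cuspidal support $(M,\sigma)$ has formal degree
\[
d(\pi)=\frac{d(\sigma)}{\ell!\,|W_\sigma|}\,
\sum_{\bQ}\,[r_{Q_0}\pi:\sigma]\cdot R(\bQ,\sigma).
\]
Here $[r_{Q_0}\pi:\sigma]$ is the multiplicity of $\sigma$ in the normalized
Jacquet module. If we sum the squares over all such $\pi$, then the
multiplicities disappear (Theorem \ref{squares}):
\[
\sum_\pi d(\pi)^2=\frac{d(\sigma)^2}{2^\ell\,\ell!\,|W_\sigma|}\,
\sum_{\bQ}R(\bQ,\sigma)^2 .
\]
For $\GL(n)$ either formula gives the formal degree of a generalized Steinberg
representation found in \cite[Theorem 6.3]{AP}.

Section 2 collects the background. In section 3 we prove an orthogonality
relation for the Euler--Poincar\'e pairing: for $\pi$ as above and $\tau$
irreducible and tempered,
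\[
\sum_{P}\langle r_P\tau,r_P\pi\rangle=\ell\cdot\langle\tau,\pi\rangle ,
\]
the sum being over the standard maximal parabolic subgroups. In section 4 we
extract from the Plancherel formula one linear equation among formal degrees
for each representation of each maximal Levi subgroup. The orthogonality
relation solves these equations, and this is carried out in section 5.

Section 6 is devoted to transfer-of-measure. Our formulas involve
$\mu^G_M$ only through its leading term at $\sigma$. It follows that two blocks
with the same graded Hecke algebra, in the sense of Solleveld \cite{So}, have
the same formal degrees up to an explicit factor. The two groups, and the two
fields, may be different.

The last section concerns the conjecture of Hiraga, Ichino and Ikeda \cite{HII},
which expresses formal degrees by adjoint $\gamma$-factors. Opdam
\cite[\S2]{O2} expected that it could be reduced to generic supercuspidal
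representations. Theorem \ref{HIIred} makes this reduction for quasi-split
groups, under three stated hypotheses on the local Langlands correspondence. We
do not prove the conjecture itself. The number $d(\sigma)$ and the rank one
$\mu$-functions of $\sigma$ remain inputs to our formulas, as the supercuspidal
formal degrees and conductors are in \cite{AP}.

\emph{Historical Note.} Heiermann \cite{He} and, for affine Hecke algebras,
Opdam \cite{O1} obtained the discrete spectrum by a residue calculus in several
variables. Heiermann proved that $\sigma$ supports a discrete series
representation exactly when it is a pole of $\mu^G_M$ of order $\ell$, and he
found identities linking formal degrees to residues of intertwining operators.
Wang \cite{Wg} computed $d(\pi)/d(\sigma)$ for $\ell=1$ and $\pi$ generic, under
some assumptions. When a type is available, Plancherel measure can be
transferred to its Hecke algebra \cite{BHK}; for tame groups see \cite{AFMO}.
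The constants in the formal degrees of affine Hecke algebras were found with
Euler--Poincar\'e methods, see \cite{Re,CO}. The conjecture of \cite{HII} is
known for unipotent representations \cite{O2,FOS}, for the principal series of
quasi-split groups \cite{Ri}, and for classical groups in characteristic zero
\cite{ILM,BP}; for ${\rm G}_2$ it follows from conjectural character identities
\cite{Ta}. We have not found the three identities displayed above in the
literature. Two devices in our proofs are borrowed: the change of rings for a
hypersurface, as in Eisenbud \cite{Ei}, and Casselman's comparison of
characters with Jacquet modules \cite{Ca}.

\section{Background: the Plancherel formula and duality}

Our references are \cite{Wald} and \cite{Ren}. Representations are smooth and
complex. We fix a minimal parabolic subgroup and a Levi factor of it, so that we
can speak of standard parabolic subgroups. The normalized induction and Jacquet
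functors are $i_P$ and $r_P$. A \emph{maximal} parabolic subgroup is understood
to be proper.

For a Levi subgroup $L$, let $\cP(L)$ be the set of parabolic subgroups with
Levi factor $L$, let $W(L)=N_G(L)/L$, and let
$\fa_L^*=X^*(A_L)\otimes\RR=X^*(L)\otimes\RR$. Each
$\lambda\in\fa_L^*\otimes\CC$ defines an unramified character $\chi_\lambda$ of
$L$, with $\chi_{u\xi}=|\xi|^u$ for $\xi\in X^*(L)$. We put
$\fa_L^{G*}=X^*(A_L/A_G)\otimes\RR$, and we fix Weyl-invariant inner products
on these spaces. An irreducible representation $Y$ of $L$ has a central
character $\omega_Y$ on $A_L$, and $\re Y\in\fa_L^*$ is defined by
$|\omega_Y|=\chi_{\re Y}|_{A_L}$. If $P=LN$ is maximal, $\varpi_P$ denotes the
generator of $X^*(A_L/A_G)$ which is positive for $P$.

We use the following two facts repeatedly.
\begin{itemize}
\item \emph{Casselman's criterion.} Let $P$ be proper and let $Y$ be a
constituent of $r_P\tau$. If $\tau$ is tempered and $P$ is maximal, then
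$\re Y=s\varpi_P$ with $s\ge0$. If $\tau$ is in the discrete series, then
$\re Y$ is a nonzero element of $\fa_L^{G*}$, for every proper $P$.
\item \emph{The Langlands classification.} The Grothendieck group of
representations of finite length with a given cuspidal support is spanned by
essentially tempered irreducible representations and properly induced
representations.
\end{itemize}

Fix any Haar measures on the Levi subgroups, compatible with conjugation. The
maximal compact subgroup of each $A_L$ is given volume $1$. This defines
$d(\delta)$ for $\delta$ in the discrete series of $L$, and we set
$d(\delta\otimes\chi)=d(\delta)$ for unramified $\chi$. For $P=LN$ we normalize
the measure on $\overline N\times N$ by $dg=\delta_P(l)\,d\bar n\,dl\,dn$. For
irreducible $Y$, the composition $J_{P|\overline P}J_{\overline P|P}$ of
standard intertwining operators on $i_P(Y\otimes\chi)$ is a scalar, rational in
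$\chi$ \cite[IV.3]{Wald}. Its inverse is denoted $\mu^G_L(Y\otimes\chi)$. With
the measures of \cite{Wald} and \cite{AP}, our $\mu^G_L$ is their
$c(G|L)^{-2}\gamma(G|L)^{-1}\mu_{G|L}$.

The function $\mu^G_L$ is invariant under conjugation and under twisting by
unramified characters of $G$. It is regular on the discrete series of $L$
\cite[V.2.1]{Wald}. If $Y$ has cuspidal support $(M,\sigma)$, then the product
formula \cite[IV.3]{Wald} gives
\begin{equation}\label{product}
\mu^G_L(Y\otimes\chi)=\frac{\mu^G_M}{\mu^L_M}(\sigma\otimes\chi)
={\rm const}\cdot\prod_\alpha\mu_\alpha(\sigma\otimes\chi).
\end{equation}
Here $\alpha$ runs through the reduced roots of $A_M$ outside $L$, taken up to
sign, $M_\alpha$ is the Levi subgroup generated by $M$ and $\pm\alpha$, and
$\mu_\alpha=\mu_M^{M_\alpha}$. We also write $\mu^G_L(\sigma\otimes\chi)$ for
\eqref{product}; this is the meaning of the factors in \eqref{defR}. By
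Harish-Chandra and Silberger (see \cite[\S3]{So}), for unitary $\sigma_0$ we have
\begin{equation}\label{rankone}
\mu_\alpha(\sigma_0\otimes\chi)=c_\alpha\prod_{\pm}
\frac{(1-X_\alpha^{\pm1})(1+X_\alpha^{\pm1})}
{(1-q_\alpha^{-1}X_\alpha^{\pm1})(1+q_{\alpha*}^{-1}X_\alpha^{\pm1})},
\end{equation}
where $c_\alpha>0$ and $q_\alpha,q_{\alpha*}\ge1$. The function
$X_\alpha(\chi_\lambda)$ is an exponential of $\langle\lambda,\alpha^\vee\rangle$
times a constant of modulus $1$.

Let $\omega$ be a unitary character of $A_G$, and let ${\rm E}_2(L,\omega)$ be the
set of discrete series representations of $L$ on which $A_G$ acts by $\omega$.
Integrating \cite[VIII.1.1]{Wald} over $A_G$ gives the following (compare
\cite[\S2]{BP}).

\begin{thm}\label{planch} {\rm The Plancherel formula.}
Let $f$ be a locally constant function on $G$ which transforms by $\omega^{-1}$
under $A_G$ and has compact support modulo $A_G$. Then
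\[
f(1)=\sum_L\frac1{|W(L)|}\int_{{\rm E}_2(L,\omega)}
\mu^G_L(\delta)\,d(\delta)\,\tr\,(i_P\delta)(f)\,d\delta ,
\]
where $L$ runs through the conjugacy classes of Levi subgroups and $P\in\cP(L)$.
\end{thm}

The canonical measure $d\delta$ is locally that of the characters of $A_L$
extending $\omega$, each connected component of which has mass $1$. For $L=G$ it
is counting measure. For maximal $P$ it is $(\log q/2\pi)\,|du|$ along the curve
$\delta\otimes\chi_{u\varpi_P}$, $u\in i\RR$. Each Bernstein component contains
only finitely many elements of ${\rm E}_2(G,\omega)$.

\begin{thm}\label{homol} Let $\Ext$ be taken in the category of representations
of $G$ on which $A_G$ acts by a fixed character. Let $\pi,\tau$ be irreducible
objects, let $\pi$ have cuspidal support $(M,\sigma)$, and let $\ell=\dim A_M/A_G$.
\begin{enumerate}
\item {\rm\cite[II.3]{SS}} $\pi$ has a finite resolution by finitely generated
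projective objects.
\item {\rm\cite{Me,OS}} If $\pi$ is in the discrete series and $\tau$ is tempered,
then $\Ext^i(\pi,\tau)=\Ext^i(\tau,\pi)=0$ for $i>0$.
\item {\rm\cite{Au}} There are an irreducible representation $\hat\pi$ and an
exact sequence
\[
0\to\pi\to C^1\to\cdots\to C^\ell\to\hat\pi\to0,\qquad
C^j=\bigoplus_P i_Pr_P\pi,
\]
where $P=LN$ is standard with $\dim A_L/A_G=j$.
\item {\rm\cite[III.3]{SS}, \cite[Theorems 1, 2]{NP}} $\Ext^i(\tau,\hat\pi)$ is
dual to $\Ext^{\ell-i}(\pi,\tau)$.
\end{enumerate}
\end{thm}

\section{Calculation of the Euler--Poincar\'e pairing}

\subsection{Change of rings}
Let $\cC$ be the category of nondegenerate modules over an idempotented algebra
$\mathcal H$. Let $z$ be an element of the centre of $\cC$ which acts injectively
on $\mathcal H$. We write $\Ext_z$ for extensions in the subcategory $\cC_z$ of
modules killed by $z$. The next lemma is standard.

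\begin{lem}\label{gysin} For $U,V$ in $\cC_z$ there is a long exact sequence
\[
\cdots\to\Ext^i_z(U,V)\to\Ext^i(U,V)\to\Ext_z^{i-1}(U,V)\to
\Ext_z^{i+1}(U,V)\to\cdots .
\]
If $V$ is irreducible and has a self-extension in $\cC$ which is not killed by
$z$, then $\Ext^i(U,V)\cong\Ext^i_z(U,V)\oplus\Ext^{i-1}_z(U,V)$ for all $i$.
\end{lem}
\begin{proof}
The object $\RHom(\mathcal H/z\mathcal H,V)$ of the derived category of $\cC_z$
has cohomology $V$ in degrees $0$ and $1$, and no other. Apply
$\RHom_{\cC_z}(U,\cdot)$ to its truncation triangle. We obtain the sequence, in
which the last arrow is composition with a class $\eta\in\Ext^2_z(V,V)$. For
$U=V$ and $i=1$, the middle arrow sends an extension to the endomorphism of $V$
induced by $z$, up to sign. Under the hypothesis, the identity of $V$ is
therefore in the image of that arrow. Hence $\eta=0$.
\end{proof}

Let $U,V$ be irreducible representations of $L$ with $\omega_U=\omega_V$. For a
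subtorus $A\subset A_L$ put
\[
p_A(U,V;t)=\sum_i\dim\Ext^i(U,V)\,t^i ,
\]
where $\Ext$ is taken among the representations on which $A$ acts by $\omega_V$.
If $\omega_U\ne\omega_V$ then all extension groups vanish, and we put $p_A=0$.

\begin{lem}\label{kunneth} We have $p_A=(1+t)^k\,p_{A_L}$, where $k=\dim A_L/A$.
\end{lem}
\begin{proof}
Write $A_L=A\times A^c\times\langle a_1,\dots,a_k\rangle$ with $A^c$ compact.
Prescribing the action of $A^c$ selects a direct factor of the category. Now apply
Lemma \ref{gysin} to $z=a_i-\omega_V(a_i)$, for $i=1,\dots,k$ in turn. This
element acts injectively on the Hecke algebra, since functions there have compact
support modulo $A\langle a_1,\dots,a_{i-1}\rangle$. For the self-extension take
$V\otimes(1+\varepsilon h)$, where $\varepsilon^2=0$ and $h\colon L\to\CC$ is a
smooth homomorphism which kills $A,a_1,\dots,a_{i-1}$ but not $a_i$.
\end{proof}

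The \emph{Euler--Poincar\'e pairing} of $L$ is
$\langle U,V\rangle=p_{A_L}(U,V;-1)$, extended bilinearly. It is invariant under
simultaneous twisting, and it vanishes on irreducible representations with
different cuspidal supports. It vanishes if either argument is properly induced,
by Lemma \ref{kunneth} and the two adjointness theorems.

Let $\delta$ be essentially discrete series and let $\tau$ be irreducible and
essentially tempered. By Theorem \ref{homol}(2), both
$\langle\tau,\delta\rangle$ and $\langle\delta,\tau\rangle$ are $1$ if
$\tau\cong\delta$ and $0$ otherwise. By the Langlands classification,
$\langle Y,\delta\rangle=\langle\delta,Y\rangle$ for all $Y$. We define
\[
\deg Y=\sum_\delta d(\delta)\,\langle Y,\delta\rangle ,
\]
a finite sum over the essentially discrete series of $L$. Thus $\deg\delta=d(\delta)$,
and $\deg$ vanishes on properly induced representations.

\subsection{The orthogonality relation}

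\begin{thm}\label{orth}
Let $\pi$ be a discrete series representation of $G$ with cuspidal support
$(M,\sigma)$, let $\ell=\dim A_M/A_G$, and let $\tau$ be irreducible and tempered.
Then
\[
\sum_P\langle r_P\tau,r_P\pi\rangle=\ell\cdot\langle\tau,\pi\rangle ,
\]
where $P$ runs through the standard maximal parabolic subgroups.
\end{thm}
\begin{proof}
We may assume that $\ell>0$ and that $\tau$ has cuspidal support $(M,\sigma)$, for
otherwise both sides are $0$. Put $\omega=\omega_\pi$ and
$\epsilon=\langle\tau,\pi\rangle\in\{0,1\}$. For each Levi subgroup $L$, let
$\cC(L)$ be the category of representations of $L$ on which $A_G$ acts by $\omega$.

\emph{Step 1: choice of $z$.} Let $O$ be the variety of unramified twists of
$\sigma$, and let $O_\omega\subset O$ be the part on which $A_G$ acts by $\omega$.
We choose a regular function $z$ on $O$, invariant under the stabilizer of $O$ in
$W(M)$, such that
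\[
z(\sigma)=0,\qquad
\frac{d}{du}\,z(\sigma\otimes\chi_{u\lambda})\Big|_{u=0}=(\re\sigma,\lambda)
\quad(\lambda\in\fa_M^*),
\]
and such that $z$ is not identically zero on any component of $O_\omega$. The
prescribed differential is $W_\sigma$-invariant, and the components of $O_\omega$
have dimension $\ell>0$. So $z$ exists, by interpolation at finitely many points
followed by averaging.

Extend $z$ by $1$ to the other Bernstein components. It is then an element of the
Bernstein centre of $G$. It acts on each $\cC(L)$, through the cuspidal support,
and the action commutes with $i_P$ and $r_P$. It is injective on the Hecke algebra
of $\cC(L)$. Indeed, if $zf=0$ then $f$ kills the representations induced from a
Zariski dense set of cuspidal data. It therefore kills all of them, and $f=0$.
Note that $z$ kills $\tau$ and every term of the sequence in Theorem
\ref{homol}(3). For $V$ of finite length in $\cC(G)_z$ put
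\[
E^i(V)=\Ext^i_z(\tau,V),\qquad
\chi_n(V)=\sum_{i\le n}(-1)^i\dim E^i(V).
\]
These dimensions are finite, by Lemma \ref{gysin} and induction on $i$.

\emph{Step 2: the middle terms.} Let $P=LN$ be proper, and let $k=\dim A_L/A_G$.
Let $V$ be a constituent of $r_P\pi$, and put $\lambda=\re V$. By Casselman's
criterion, $\lambda$ is a nonzero element of $\fa_L^{G*}$. The cuspidal support
$\sigma'$ of $V$ is $G$-conjugate to $\sigma$, and $\lambda$ is the orthogonal
projection of $\re\sigma'$ to $\fa_L^*$. Hence
\[
\frac{d}{du}\,z(V\otimes\chi_{u\lambda})\Big|_{u=0}=(\re\sigma',\lambda)
=(\lambda,\lambda)\neq0 .
\]
The family $V\otimes\chi_{u\lambda}$, taken modulo $u^2$, is therefore a
self-extension of $V$ in $\cC(L)$ which is not killed by $z$. For each constituent
$U$ of $r_P\tau$, Lemmas \ref{gysin} and \ref{kunneth} now give
\[
\sum_i\dim\Ext^i_z(U,V)\,t^i=(1+t)^{k-1}p_{A_L}(U,V;t).
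\]
The functors $r_P$ and $i_P$ are exact and adjoint between $\cC(G)_z$ and
$\cC(L)_z$, so $E^i(i_Pr_P\pi)=\Ext^i_z(r_P\tau,r_P\pi)$. We conclude that
$E^i(C^j)=0$ for large $i$, and that for large $n$
\[
\chi_n(C^1)=\sum_{P\ {\rm maximal}}\langle r_P\tau,r_P\pi\rangle,\qquad
\chi_n(C^j)=0\quad(j\ge2).
\]

\emph{Step 3: the end terms.} By Theorem \ref{homol}(2) and (4),
$\Ext^*(\tau,\pi)$ is concentrated in degree $0$ and $\Ext^*(\tau,\hat\pi)$ is
concentrated in degree $\ell$. Each has dimension $\epsilon$. The long exact
sequence of Lemma \ref{gysin} then shows that $E^i(\pi)$ has dimension $\epsilon$
for $i=0,2,4,\dots$, that $E^i(\hat\pi)$ has dimension $\epsilon$ for
$i=\ell,\ell+2,\dots$, and that all the other groups vanish.

Break the sequence of Theorem \ref{homol}(3) into short exact sequences
$0\to K^{j-1}\to C^j\to K^j\to0$, with $K^0=\pi$ and $K^\ell=\hat\pi$. For large $n$
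we have $E^n(C^j)=0$, and therefore
$\chi_n(K^{j-1})=\chi_n(C^j)-\chi_{n-1}(K^j)$. With $n=2m$ large, we obtain
\[
\chi_{2m}(C^1)=\chi_{2m}(\pi)-(-1)^\ell\chi_{2m-\ell}(\hat\pi)
=\epsilon(m+1)-\epsilon(m-\ell+1)=\epsilon\,\ell. \qedhere
\]
\end{proof}

\section{The residue formula}

Throughout this section $P=LN$ is a maximal parabolic subgroup. For an irreducible
representation $Y$ of $L$ we put
\[
R_P(Y)=\log q\cdot\Res_{u=0}\,\mu^G_L(Y\otimes\chi_{u\varpi_P}).
\]
This number depends only on the cuspidal support of $Y$. Since
$\varpi_{\overline P}=-\varpi_P$, we have $R_{\overline P}(Y)=-R_P(Y)$.

\begin{thm}\label{residue}
Suppose that $\re Y=s\varpi_P$ with $s\ge0$. Then
\[
\sum_\pi d(\pi)\,\langle Y,r_P\pi\rangle=\deg Y\cdot R_P(Y),
\]
where $\pi$ runs through the discrete series of $G$. If $\deg Y\ne0$, then
$\mu^G_L(Y\otimes\chi_{u\varpi_P})$ has at most a simple pole at $u=0$.
\end{thm}
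\begin{proof}
Let $s=0$. The left side vanishes by Casselman's criterion. If $\deg Y\neq0$ then
$Y$ has the cuspidal support of a discrete series representation, so $\mu^G_L$ is
regular at $Y$. This settles the case $s=0$.

For the rest of the proof $Y$ has unitary central character, and we prove the
theorem for its twists by $\chi_{u\varpi_P}$ with $\Re u>0$. Let $\omega$ be the
restriction of $\omega_Y$ to $A_G$. There are a surjective homomorphism
$v\colon L\to\ZZ$ and an integer $c\geq1$ such that $v(A_L)=c\ZZ$ and
$\chi_{u\varpi_P}=x^v$, where $x=q^{-u/c}$. We write $Y_x=Y\otimes x^v$.

\emph{Step 1: test functions on $L$.} Resolve $Y$ as in Theorem \ref{homol}(1).
Each term is the image of an idempotent matrix over the Hecke algebra of $L$ with
central character $\omega_Y$. The alternating sum of the traces of these matrices
is a function $f_Y$, compactly supported modulo $A_L$, such that
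$\tr U(f_Y)=\langle Y,U\rangle$ whenever $U$ is irreducible with
$\omega_U=\omega_Y$. Put
\[
f_n=c\cdot f_Y\cdot1_{\{v=n\}},
\]
a function with compact support modulo $A_G$. For $U$ of finite length, with $A_G$
acting by $\omega$, we claim that
\begin{equation}\label{tracefn}
\tr U(f_n)=\sum_{x\in\CC^\times}x^n\,\langle Y_x,U\rangle .
\end{equation}
We may take $U$ irreducible. Both sides vanish unless $\omega_U=\omega_Y$ on
$A_L\cap\ker v$. In that case the $x$ with $\omega_U=\omega_{Y_x}$ form a coset of
the $c$-th roots of unity, and for these $x$ we have
$\langle Y_x,U\rangle=\tr\,(U\otimes x^{-v})(f_Y)$. Summing over the coset gives
\eqref{tracefn}, because $(A_L\cap\ker v)/A_G$ has volume $1$. In particular, $f_n$
has trace $0$ on properly induced representations.

\emph{Step 2: test functions on $G$.} Let $K=K_{\overline N}K_LK_N$ be a compact
open subgroup with an Iwahori decomposition, such that $f_Y$ is bi-invariant under
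$K_L$. Call $l\in L$ positive if $lK_Nl^{-1}\subset K_N$ and
$l^{-1}K_{\overline N}\,l\subset K_{\overline N}$. Let $T_l=e_K*l*e_K$, where $e_K$
is the idempotent of $K$. Fix a positive $a\in A_L$ with $v(a)>0$. Up to a scalar,
$f_{n+v(a)}$ is the translate of $f_n$ by $a$. So for large $n$ the support of
$f_n$ consists of positive elements. Put
\[
F_n=\int_{L/A_G}f_n(l)\,\delta_P(l)^{-1/2}\,T_l\,dl ,
\]
and regard it as a function on $G$ transforming by $\omega^{-1}$. For $n\neq0$ we
have $F_n(1)=0$, since $v$ vanishes on $K_LA_G$.

Let $\Pi$ be a representation of $G$ of finite length on which $A_G$ acts by
$\omega$. We argue as in \cite{Ca}. The map $\Pi^K\to(\Pi_N)^{K_L}$ is onto, it
carries $T_l$ to $e_{K_L}*l*e_{K_L}$ for positive $l$, and $T_a$ is nilpotent on
its kernel. For positive $l$ we also have $T_aT_l=T_lT_a=T_{al}$. Thus, for large
$n$, $F_n$ is a multiple of the product of $T_a$ and $F_{n-v(a)}$, which commute.
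It is therefore nilpotent on the kernel, and
\begin{equation}\label{cass}
\tr\Pi(F_n)=\tr\,(r_P\Pi)(f_n)
\end{equation}
for all $n$ beyond a bound which does not depend on $\Pi$.

\emph{Step 3: the Plancherel formula.} Apply Theorem \ref{planch} to $F_n$. Let
$\Pi$ be induced from a discrete series representation $\delta$ of a proper Levi
subgroup $L'$. By the geometric lemma, $r_P\Pi$ is a sum of properly induced
representations unless $L'$ is conjugate to $L$. If $L'=L$, it is
$\sum_{w\in W(L)}w\delta$ plus such representations. By \eqref{tracefn} and
\eqref{cass}, for large $n$,
\[
0=\sum_\pi d(\pi)\sum_xx^n\langle Y_x,r_P\pi\rangle
+\int_{{\rm E}_2(L,\omega)}\mu^G_L(\delta)\,d(\delta)
\sum_xx^n\langle Y_x,\delta\rangle\,d\delta .
\]
The first sum is finite, and only $x$ with $|x|<1$ occur in it.

In the integral, write $\delta=\delta'\otimes x^v$ with $\omega_{\delta'}=\omega_Y$
and $|x|=1$. Then $d\delta=c\,dx/(2\pi ix)$. If $\langle Y,\delta'\rangle\neq0$, then
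$\mu^G_L(\delta)=\mu^G_L(Y_x)$ by \eqref{product}. So the integral is $0$ if
$\deg Y=0$, and otherwise it equals
\[
\deg Y\cdot\frac{c}{2\pi i}\oint_{|x|=1}x^n\,\mu^G_L(Y_x)\,\frac{dx}x .
\]
For large $n$ there is no pole at $x=0$. Since $c\,dx/x=-\log q\,du$, we arrive at
\[
\sum_{0<|x|<1}x^n\sum_\pi d(\pi)\langle Y_x,r_P\pi\rangle
=\deg Y\sum_{0<|x|<1}x^n\log q\,
\Res_{u=0}\big(q^{-nu/c}\mu^G_L(Y_x\otimes\chi_{u\varpi_P})\big).
\]
At a pole of order $k$, the residue on the right is a polynomial in $n$ of degree
$k-1$. The sequences $n\mapsto n^jx^n$ are linearly independent on every half-line.
Comparing their coefficients proves both assertions.
\end{proof}

\section{Formal degrees and the Bernstein components}

We fix $(M,\sigma)$ and keep the notation $\ell$, $W_\sigma$, $R(\bQ,\sigma)$ of the
Introduction. The representation $\sigma$ need not be unitary.

\subsection{The formal degree formula}

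\begin{lem}\label{recursion}
Let $X$ be a representation of $G$ of finite length whose constituents have
cuspidal support $(M,\sigma)$. Then
\[
\ell\cdot\deg X=\sum_P\sum_Y\,[r_PX:Y]\cdot\deg Y\cdot R_P(Y),
\]
where $P=LN$ is standard and maximal, and $Y$ runs through the irreducible
representations of $L$.
\end{lem}
\begin{proof}
Both sides are additive in $X$ and invariant under unramified twists. By the
Langlands classification there are two cases to consider.

Let $X$ be irreducible and tempered. By Theorem \ref{orth},
\[
\ell\cdot\deg X=\sum_\pi d(\pi)\sum_P\langle r_PX,r_P\pi\rangle
=\sum_P\sum_Y[r_PX:Y]\sum_\pi d(\pi)\langle Y,r_P\pi\rangle .
\]
By Casselman's criterion, Theorem \ref{residue} applies to every $Y$ which occurs.
This gives the result.

Let $X=i_QU$, where $Q=L'N'$ is maximal and $U$ is irreducible. The left side is $0$.
The linear form $Y\mapsto\deg Y\cdot R_P(Y)$ kills properly induced representations,
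since $R_P$ depends only on the cuspidal support. By the geometric lemma, the right
side therefore has one term for each pair $(P,w)$ with $wL'=L$, where the Weyl
group element $w$ is taken modulo the Weyl group of $L'$. That term is
$\deg U\cdot R_{w^{-1}P}(U)$. The map $(P,w)\mapsto w^{-1}P$ is a bijection onto
$\cP(L')=\{Q,\overline Q\}$. The sum is $\deg U\cdot(R_Q(U)+R_{\overline Q}(U))=0$.
\end{proof}

\begin{thm}\label{main}
For every irreducible representation $X$ of $G$ with cuspidal support $(M,\sigma)$
we have
\[
\deg X=\frac{d(\sigma)}{\ell!\,|W_\sigma|}\,
\sum_{\bQ}\,[r_{Q_0}X:\sigma]\cdot R(\bQ,\sigma).
\]
If $X$ is in the discrete series, this is the formal degree of $X$.
\end{thm}
\begin{proof}
Apply Lemma \ref{recursion} to $X$, then to the constituents of each $r_PX$, and so
on. After $\ell$ steps we reach supercuspidal representations $\sigma'$, for which
$\deg\sigma'=d(\sigma')$. By the transitivity of Jacquet functors and
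\eqref{product},
\[
\ell!\cdot\deg X=d(\sigma)\sum_{(\bQ',\sigma')}[r_{Q'_0}X:\sigma']\cdot
R(\bQ',\sigma').
\]
Here $\bQ'$ is a chain of length $\ell$ of standard parabolic subgroups, and
$(L'_0,\sigma')$ is conjugate to $(M,\sigma)$. Each pair $(\bQ,\sigma)$ is conjugate
to exactly one such pair $(\bQ',\sigma')$. The fibres of this surjective map are the
orbits of $W_\sigma$ on flags. These orbits are free, because $W(M)$ acts freely on
$\cP(M)$.
\end{proof}

Combining this with Theorem \ref{planch} and \eqref{product}, we obtain the
Bernstein component $\nu_\Omega$ of Plancherel measure, for every component $\Omega$
of the Bernstein variety.

\begin{corollary}
The measure $\nu_\Omega$ is carried by the representations $i_P\delta$, where
$\delta$ is a discrete series representation of a Levi subgroup $L$ whose cuspidal
support $(M,\sigma)$ lies in $\Omega$. On the set of such $\delta$, taken modulo
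$W(L)$, we have
\[
d\nu_\Omega(\delta)=\frac{d(\sigma)\cdot\mu^G_L(\sigma)}{k!\,|W^L_\sigma|}\,
\sum_{\bQ}\,[r_{Q_0}\delta:\sigma]\cdot R(\bQ,\sigma)\cdot d\delta .
\]
Here $k=\dim A_M/A_L$, the group $W_\sigma^L$ is the stabilizer of $\sigma$ in
$N_L(M)/M$, and $\bQ$ runs through the flags of $L$.
\end{corollary}

\subsection{The sum of squares}

\begin{thm}\label{squares}
Let $\pi$ run through the essentially discrete series representations of $G$ with
cuspidal support $(M,\sigma)$. Then
\[
\sum_\pi d(\pi)^2=\frac{d(\sigma)^2}{2^\ell\,\ell!\,|W_\sigma|}\,
\sum_{\bQ}R(\bQ,\sigma)^2 .
\]
\end{thm}
\begin{proof}
We may assume that $\sigma$ is unitary on $A_G$. Put $\Delta=\sum_\pi d(\pi)\,\pi$.
Below, $P=LN$ is standard and maximal, and $\delta$ runs through the essentially
discrete series representations of $L$ whose cuspidal support is $G$-conjugate to
$(M,\sigma)$. By Theorems \ref{orth} and \ref{residue},
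\begin{align*}
\ell\sum_\pi d(\pi)^2&=\sum_P\langle r_P\Delta,r_P\Delta\rangle
=\sum_P\sum_Y[r_P\Delta:Y]\cdot\deg Y\cdot R_P(Y)\\
&=\sum_P\sum_\delta d(\delta)\,R_P(\delta)\,\langle r_P\Delta,\delta\rangle .
\end{align*}
Write $\re\delta=s\varpi_P$. The number
$\langle r_P\Delta,\delta\rangle=\langle\delta,r_P\Delta\rangle$ is
$d(\delta)R_P(\delta)$ if $s\geq0$, and is $0$ if $s\le0$. The involution
$(P,\delta)\mapsto(\overline P,\delta)$ of the set of conjugacy classes of pairs
changes the sign of $s$ and preserves $R_P(\delta)^2$. Hence
\[
2\ell\sum_\pi d(\pi)^2=\sum_P\sum_\delta d(\delta)^2R_P(\delta)^2,
\]
with no condition on $s$. Group the $\delta$ according to their cuspidal support in
$L$, and use induction on $\ell$. This gives
\[
2^\ell\,\ell!\sum_\pi d(\pi)^2=d(\sigma)^2\sum_{(\bQ',\sigma')}R(\bQ',\sigma')^2,
\]
with the same index set as in the proof of Theorem \ref{main}. We conclude as we did
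there.
\end{proof}

\subsection{Evaluation of the residues}
Put $\fa=\fa_M^{G*}$ and $\Lambda=X^*(A_M/A_G)$. Let $o_\alpha$ be the order of
$\mu_\alpha$ at $\sigma$. By \eqref{product}, the leading term of
$\mu^G_M(\sigma\otimes\chi_{\lambda/\log q})$ at $\lambda=0$ is a rational function
on $\fa$ of the form
\[
\mu^\flat_\sigma(\lambda)=C_\sigma\prod_\alpha
\langle\lambda,\alpha^\vee\rangle^{o_\alpha},\qquad C_\sigma\neq0 .
\]
Distinct factors correspond to distinct hyperplanes. We call a hyperplane
\emph{polar} if $o_\alpha<0$.

A flag $\bQ$ determines the subspaces $V_i=\fa_{L_i}^{G*}$, with
$\fa=V_0\supset\cdots\supset V_\ell=0$, and the vectors
$\varpi_i\in V_{i-1}\setminus V_i$. Let $\Sigma_i$ be the set of those $\alpha$ for
which $\alpha^\vee$ vanishes on $V_i$ but not on $V_{i-1}$, and let
$n_i=\sum_{\alpha\in\Sigma_i}o_\alpha$.

\begin{lem}\label{leading}
The number $R(\bQ,\sigma)$ is real. It vanishes unless $n_i=-1$ for all $i$, and in
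that case
\[
R(\bQ,\sigma)=C_\sigma\prod_{i=1}^\ell\ \prod_{\alpha\in\Sigma_i}
\langle\varpi_i,\alpha^\vee\rangle^{o_\alpha}.
\]
\end{lem}
\begin{proof}
The $i$-th function in \eqref{defR} has order $n_i$ at $u=0$. Suppose that $L_{i-1}$
has an essentially discrete series representation $\delta$ with cuspidal support
$(M,\sigma)$; this holds for $i=1$. After a twist, Theorem \ref{residue} applies to
$\delta$ and to one of the two parabolic subgroups of $L_i$ with Levi factor
$L_{i-1}$. It shows that $n_i\ge-1$ and that the $i$-th residue is real. If this
residue is nonzero, it also shows that $L_i$ has an essentially discrete series
representation with cuspidal support $(M,\sigma)$. By induction, either some residue
vanishes, or all the poles are simple and all the residues are real. At a simple
pole the residue is the leading coefficient, which gives the formula.
\end{proof}

Thus, if the $\alpha^\vee$ are rational on $\Lambda$, then
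$d(\pi)/(C_\sigma\,d(\sigma))$ is a rational number which can be read off from the
Jacquet modules of $\pi$.

For example, let $\rho$ be a unitary supercuspidal representation of $\GL(m)$, with
torsion number $r$ and conductor $f=f(\rho^\vee\times\rho)$. Let $\pi=\St(\rho,e)$,
and use the measures of \cite{AP}. The representation $\pi$ is determined among the
discrete series by its cuspidal support, and its nonzero Jacquet modules are
essentially discrete series. By Theorem \ref{residue}, $d(\pi)=d(\rho)^eR(\bQ,\sigma)$
for each flag with $Q_0$ upper triangular, where $\sigma=r_{Q_0}\pi$. Take
$L_i=\GL((i+1)m)\times\GL(m)^{e-i-1}$. By \cite[Theorem 4.4]{AP}, the $i$-th factor
of \eqref{defR} is
\[
\gamma(L_i|L_{i-1})\cdot q^{i(f+r)}\cdot\frac{im}{(i+1)r}\cdot
\frac{(q^r-1)(q^{ir}-1)}{q^{(i+1)r}-1}.
\]
The product telescopes, and we recover \cite[Theorem 6.3]{AP}:
\[
\frac{d(\pi)}{d(\rho)^e}=\gamma(G|M)\cdot\frac{m^{e-1}}{r^{e-1}e}\cdot
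q^{(e^2-e)(f+r)/2}\cdot\frac{(q^r-1)^e}{q^{er}-1}.
\]

For a second example, let $G$ be split of type ${\rm G}_2$, and let $\sigma$ be the
unramified character attached to the subregular unipotent class. Then
$|W_\sigma|=2$, and in suitable coordinates on $\Lambda$
\[
\mu^\flat_\sigma=\frac{C\,y^2}{x(x+y)(x+2y)(x+3y)} .
\]
Each of the four polar lines carries four flags. The corresponding values of $|R|$
are $|C|/6$, $|C|/2$, $|C|/2$, $|C|/6$. Theorem \ref{squares} gives
\[
\sum_\pi\frac{d(\pi)^2}{d(\sigma)^2}=\frac5{36}\,C^2=
\Big(\frac16\,C\Big)^2+\Big(\frac26\,C\Big)^2 ,
\]
in agreement with the constants $1/6$ and $2/6$ in \cite{Re}.

\section{Transfer-of-measure}

Let $(G',M',\sigma')$ be a second triple, over a field $F'$ with residue cardinality
$q'$. Its invariants are marked by primes. Suppose that there are a linear
isomorphism $\iota\colon\fa\to\fa'$ and a constant $C$ such that
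\begin{equation}\label{match}
\mu^\flat_\sigma=C\cdot\mu^\flat_{\sigma'}\circ\iota .
\end{equation}
We put
\[
I=\frac{{\rm covol}(\Lambda')}{{\rm covol}(\iota\Lambda)},\qquad
\kappa=C\cdot I\cdot\frac{d(\sigma)}{d(\sigma')} .
\]
Recall that $\cP(M)$ is in bijection with the chambers cut out in $\fa$ by the
hyperplanes $\alpha^\vee=0$.

\begin{thm}\label{transfer} Assume \eqref{match}.
\begin{enumerate}
\item With $\pi$ and $\pi'$ as in Theorem \ref{squares}, we have
\[
|W_\sigma|\sum_\pi d(\pi)^2=|\kappa|^2\cdot|W_{\sigma'}|\sum_{\pi'}d(\pi')^2 .
\]
\item Let $X,X'$ be irreducible, with cuspidal supports $\sigma,\sigma'$. Suppose
that $[r_PX:\sigma]=[r_{P'}X':\sigma']$ whenever the image under $\iota$ of the
chamber of $P$ meets the chamber of $P'$. Then
\[
|W_\sigma|\cdot\deg X=\kappa\cdot|W_{\sigma'}|\cdot\deg X' .
\]
\end{enumerate}
\end{thm}
\begin{proof}
Let $R(\bQ,\sigma)\neq0$. By Lemma \ref{leading}, each $V_i$ is the intersection of
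$V_{i-1}$ with a polar hyperplane. By \eqref{match}, $\iota$ matches the hyperplanes
with $o_\alpha\neq0$, together with their orders. An intersection of root
hyperplanes is the subspace attached to a Levi subgroup. So there is a unique flag
$\bQ'$ such that
\[
V_i'=\iota V_i,\qquad \iota\varpi_i\equiv c_i\,\varpi_i'\pmod{V'_i},\qquad c_i>0,
\]
and it has $n_i'=-1$ for all $i$. We obtain a bijection between the flags with
$R\ne0$ on the two sides.

The lattice $\Lambda$ is filtered by the sublattices $X^*(A_M/A_{L_i})$, with
successive quotients $\ZZ\varpi_i$. Hence the $\varpi_i$ span a lattice with the same
covolume as $\Lambda$, and $\prod c_i=I^{-1}$. In Lemma \ref{leading}, the $i$-th
factor is homogeneous of degree $-1$ in $\varpi_i$ and depends only on $\varpi_i$
modulo $V_i$. Therefore
\[
R(\bQ,\sigma)=C\cdot I\cdot R(\bQ',\sigma').
\]
Now (1) follows from Theorem \ref{squares}. For small $\varepsilon>0$, the vector
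$\sum_i\varepsilon^{\ell-i}\varpi_i$ lies in the chamber of $Q_0$, and its image lies
in the chamber of $Q'_0$. So (2) follows from Theorem \ref{main}.
\end{proof}

To check the hypothesis of (2) we need to cross walls.

\begin{lem}\label{wall}
Let $P_1,P_2\in\cP(M)$ be adjacent along the wall of $\alpha$. If $\mu_\alpha$ is
regular at $\sigma$, then $[r_{P_1}X:\sigma]=[r_{P_2}X:\sigma]$ for all $X$ of finite
length.
\end{lem}
\begin{proof}
By transitivity we may assume that $G=M_\alpha$, so that $P_2=\overline{P_1}$. The
equality holds for $X=i_{P_1}\sigma$. By Theorem \ref{squares}, no essentially
discrete series representation has cuspidal support $\sigma$. By the Langlands
classification, it remains to treat the case where $\sigma$ is unitary and $X$ is a
summand of $i_{P_1}\sigma$. Then $X$ is unitary, $r_{P_2}X$ is the Hermitian dual of
$r_{P_1}X$, and $\sigma$ is its own Hermitian dual.
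\end{proof}

Let $\sigma_0$ be a unitary supercuspidal representation of $M$. Solleveld
\cite[Theorems B, C]{So} attaches to it a twisted graded Hecke algebra
${\mathbb H}(\sigma_0)$. (We discard the polynomial factor coming from $\fa_G^*$.) It
is defined by the following data on $\fa$:
\begin{itemize}
\item the root system $\Sigma$ of those $\alpha$ with $\mu_\alpha(\sigma_0)=0$, with
a positive system coming from some $P_0\in\cP(M)$;
\item parameters $k_\alpha>0$, such that the real poles of
$\mu_\alpha(\sigma_0\otimes\chi_{\lambda/\log q})$ lie at
$\langle\lambda,\alpha^\vee\rangle=\pm k_\alpha$;
\item the group $W_{\sigma_0}$, which contains the Weyl group of $\Sigma$, and a
$2$-cocycle on it.
\end{itemize}
He proves that the finite-dimensional ${\mathbb H}(\sigma_0)$-modules with real
weights are equivalent to the representations of finite length supported on the real
twists of $\sigma_0$. The equivalence preserves discrete series and commutes with
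Jacquet restriction. In particular, the multiplicity of the weight $\lambda$ in the
module of $X$ is $[r_{P_0}X:\sigma_0\otimes\chi_{\lambda/\log q}]$.

\begin{corollary}\label{hecke}
Let $\iota\colon\fa\to\fa'$ identify the data of ${\mathbb H}(\sigma_0)$ with those
of ${\mathbb H}(\sigma'_0)$. Let $\pi$ and $\pi'$ be discrete series representations
of $G$ and $G'$ which correspond to the same module, and let $\lambda$ be a weight of
that module. Then \eqref{match} holds for
$\sigma=\sigma_0\otimes\chi_{\lambda/\log q}$ and
$\sigma'=\sigma'_0\otimes\chi_{\iota\lambda/\log q'}$, and
\[
d(\pi)=\kappa\cdot d(\pi').
\]
\end{corollary}
\begin{proof}
By \eqref{rankone}, $o_\alpha=0$ for $\alpha\notin\Sigma$. For $\alpha\in\Sigma$, the
order $o_\alpha$ is $2$ if $\langle\lambda,\alpha^\vee\rangle=0$, is $-1$ if
$\langle\lambda,\alpha^\vee\rangle=\pm k_\alpha$, and is $0$ otherwise. This proves
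\eqref{match}. The group $W_\sigma$ is the stabilizer of $\lambda$ in $W_{\sigma_0}$,
so $|W_\sigma|=|W_{\sigma'}|$.

Let the chambers of $P$ and $P'$ meet, via $\iota$. Choose $w$ in the Weyl group of
$\Sigma$ such that $wP$ and $P_0$ lie in the same chamber for $\Sigma$. The same is
then true of $wP'$ and $P'_0$. By Lemma \ref{wall},
\[
[r_P\pi:\sigma]=[r_{wP}\pi:w\sigma]=[r_{P_0}\pi:w\sigma],
\]
which is the multiplicity of the weight $w\lambda$. The same holds for $\pi'$, and
Theorem \ref{transfer}(2) applies.
\end{proof}

Applied to Levi subgroups and combined with \eqref{product}, the corollary also
compares the Plancherel densities on the continuous spectrum. It extends to all
reductive groups the kind of comparison made in \cite[Theorems 6.12 and 7.2]{AP}.

\section{The quasi-split case: adjoint $\gamma$-factors}

Let $G$ be quasi-split. Fix an additive character $\psi$ whose conductor is the ring
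of integers, and give the Levi subgroups the Haar measures attached to $\psi$ in
\cite{HII}. We omit $\psi$ from the $\gamma$-factors. Let $G^\natural\subset G^\vee$
be the dual group of $G/A_G$, with Lie algebra $\fg^\natural$. Let
$\varphi\colon W_F\times\SL_2(\CC)\to{}^LG$ be a bounded discrete parameter, and let
$S$ be its centralizer in $G^\natural$, a finite group. The members $\pi_\rho$ of the
packet of $\varphi$ should be indexed by the irreducible representations $\rho$ of
$S$ which are trivial on $S\cap Z(G^\vee)$. With our measure on $A_G$, the conjecture
of \cite{HII} is that $d(\pi_\rho)$ equals
\[
d^{\rm conj}(\rho)=\zeta^{\dim A_G}\cdot\frac{\dim\rho}{|S|}\cdot
|\gamma(0,\fg^\natural\circ\varphi)|,\qquad\zeta=(1-q^{-1})^{-1}.
\]

Let $J$ be the centralizer of $\varphi(W_F)$ in $G^\natural$, with Lie algebra $\fj$.
Since $S$ is finite, $J^\circ$ is semisimple, and its centralizer $Z$ in $J$ is a
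finite normal subgroup of $S$. Let $N,h\in\fj$ be the images of the standard
nilpotent and semisimple elements of $\mathfrak{sl}_2$. Let $T$ be a maximal torus of
$J^\circ$ whose Lie algebra $\ft$ contains $h$. The centralizer of $T$ in ${}^LG$ is
${}^LM$, for a Levi subgroup $M$ of $G$, and
\[
\varphi_M(w)=\varphi\big(w,{\rm diag}(|w|^{1/2},|w|^{-1/2})\big)
\]
is a discrete parameter for $M$. We define $M^\natural$, $\fm^\natural$ and $S_M$
for $(M,\varphi_M)$ as we did for $(G,\varphi)$. The generic member $\sigma$ of the
packet of $\varphi_M$ should be supercuspidal, with formal degree
\[
d^{\rm conj}(\sigma)=\zeta^{\dim A_M}\cdot|S_M|^{-1}\cdot
|\gamma(0,\fm^\natural\circ\varphi_M)| .
\]

Let $\mathcal B_N$ be the Springer fibre of $N$ for $J^\circ$. The group
$S_0=(S\cap J^\circ)/Z(J^\circ)$ is a normal subgroup of $S/Z$, and it acts on
$H^*(\mathcal B_N)$. Let ${\rm Spr}_0$ be the set of its irreducible representations
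which occur there. Let ${\rm Spr}$ be the set of irreducible representations of $S/Z$
which lie over ${\rm Spr}_0$.

Suppose given distinct discrete series representations $\pi_\rho$ of $G$ and a
supercuspidal representation $\sigma$ of $M$. We consider three properties.
\begin{enumerate}
\item[(H1)] The group $W_\sigma$ is the stabilizer of the class of $\varphi_M$, and
for all $\lambda$
\[
|\mu^G_M(\sigma\otimes\chi_\lambda)|=
|\gamma(0,(\fg^\vee/\fm^\vee)\circ\varphi_{M,\lambda})| ,
\]
where $\varphi_{M,\lambda}$ is the twist of $\varphi_M$ by the parameter of
$\chi_\lambda$.
\item[(H2)] The discrete series representations with cuspidal support $(M,\sigma)$
are the $\pi_\rho$ with $\rho\in{\rm Spr}$.
\item[(H3)] The number $d(\pi_\rho)/\dim\rho$ does not depend on $\rho$.
\end{enumerate}
All three are expected of the local Langlands correspondence. The formula in (H1) is
Langlands' conjecture on $\mu$-functions; Shahidi \cite{Sh} proved it for generic
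$\sigma$, with his $\gamma$-factors in place of the Galois ones. Property (H2) is a
case of the cuspidal support conjecture of \cite{AMS}. In characteristic zero, (H3)
follows from the stability of the packet, by the argument of \cite[\S9]{Sh}.

\begin{thm}\label{HIIred}
Put $\theta=d(\sigma)/d^{\rm conj}(\sigma)$. If {\rm(H1)} and {\rm(H2)} hold, then
\[
\sum_{\rho\in{\rm Spr}}d(\pi_\rho)^2=\theta^2\sum_{\rho\in{\rm Spr}}
d^{\rm conj}(\rho)^2 .
\]
If {\rm(H3)} also holds, then $d(\pi_\rho)=\theta\cdot d^{\rm conj}(\rho)$ for all
$\rho$. In that case the conjecture holds for the packet of $\varphi$ if and only if
it holds for $\sigma$.
\end{thm}
\begin{proof}
Let $\tilde J$ be the simply connected cover of $J^\circ$. Let $G'$ be the split
adjoint group with dual group $\tilde J$, over a $p$-adic field with residue
cardinality $q$. Let $\sigma'$ be the unramified character of its split maximal torus
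$M'$ with parameter $w\mapsto|w|^{h/2}$. Then $d(\sigma')=\zeta^\ell$. The discrete
series representations of $G'$ with cuspidal support $\sigma'$ are indexed by
${\rm Spr}_0$ \cite{KL}. The conjecture is known for them \cite{Re,O2,FOS}:
\begin{equation}\label{iwahori}
d(\pi'_{\rho_0})=\frac{\dim\rho_0}{|S_0|\,|Z(\tilde J)|}\cdot
|\gamma(0,\fj\circ\varphi)|\qquad(\rho_0\in{\rm Spr}_0).
\end{equation}
We have $\fa=X_*(T)\otimes\RR=\fa'$. We apply Theorem \ref{transfer}(1) with $\iota$
the identity, and compute each of its terms.

\emph{The constant $C$.} Write $\fg^\vee/\fm^\vee=(\fj/\ft)\oplus\fn$, where
$\varphi(W_F)$ has no nonzero invariants in $\fn$. By the Gindikin--Karpelevich
formula, the $\gamma$-factor of $\fj/\ft$ is $\mu^{G'}_{M'}$. The eigenvalues of
Frobenius on the inertia invariants of $\fn\circ\varphi_M$ have the form $\xi q^{k/2}$,
with $|\xi|=1$, $\xi\ne1$ and $k\in\ZZ$. So the $\gamma$-factor of $\fn$ is regular
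and nonzero at $\lambda=0$. By (H1), \eqref{match} holds with
$|C|=|\gamma(0,\fn\circ\varphi_M)|$. The $\gamma$-factor of a Weil--Deligne
representation does not depend on the monodromy operator, and therefore
\[
|\gamma(0,\fg^\natural\circ\varphi)|=|\gamma(0,\fj\circ\varphi)|\cdot
|\gamma(0,\fm^\natural\circ\varphi_M)|\cdot|C| .
\]

\emph{The index $I$.} The map from $T$ to the dual torus of $A_M/A_G$ is an isogeny
with kernel $T\cap M^\natural$. Hence $[\Lambda:X_*(T)]=|T\cap M^\natural|$ and
$M^\vee\cap G^\natural=TM^\natural$. Since $S_M=J\cap M^\natural$, the centralizer
$Z_J(T)$ equals $TS_M$. It also equals $TZ$, because an automorphism of $J^\circ$
which fixes $T$ pointwise is conjugation by an element of $T$. Thus
\[
|S_M|=[\Lambda:X_*(T)]\cdot|Z|/|Z(J^\circ)| .
\]
The lattice $\Lambda'$ is the coroot lattice of $J^\circ$, of index
$|Z(\tilde J)|/|Z(J^\circ)|$ in $X_*(T)$. We obtain
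\[
I=|S_M|\cdot|Z(\tilde J)|/|Z| .
\]

\emph{The stabilizers.} Put $b=[S/Z:S_0]$. The centralizer of $\varphi_M$ in
$G^\natural$ is $J_h=Z_J(h)$. By (H1), $W_\sigma=N_{J_h}(T)/TZ$. The group
$Z_{J^\circ}(h)$ is connected. By Malcev's theorem, $\mathfrak{sl}_2$-triples with the
same $h$ are conjugate under it, so $J_h=S\cdot Z_{J^\circ}(h)$. It follows that
\[
|W_\sigma|=[SJ^\circ:ZJ^\circ]\cdot|W_{\sigma'}|=b\cdot|W_{\sigma'}| .
\]
The set ${\rm Spr}_0$ is stable under conjugation by $S$. By Frobenius reciprocity,
\[
\sum_{\rho\in{\rm Spr}}(\dim\rho)^2=b\sum_{\rho_0\in{\rm Spr}_0}(\dim\rho_0)^2 .
\]

Now substitute these values and \eqref{iwahori} in Theorem \ref{transfer}(1). Using
(H2) and $|S|=b\,|Z|\,|S_0|$, we find
\begin{align*}
\sum_{\rho\in{\rm Spr}}d(\pi_\rho)^2
&=\theta^2\,\zeta^{2\dim A_G}\,|\gamma(0,\fg^\natural\circ\varphi)|^2
\sum_{\rho_0\in{\rm Spr}_0}\frac{(\dim\rho_0)^2}{b\,|Z|^2\,|S_0|^2}\\
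&=\theta^2\sum_{\rho\in{\rm Spr}}d^{\rm conj}(\rho)^2 .
\end{align*}
Under (H3), the positive number $d(\pi_\rho)/d^{\rm conj}(\rho)$ does not depend on
$\rho$. Since ${\rm Spr}$ contains the trivial representation, this number is
$\theta$.
\end{proof}

\end{document}
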